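\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Guard}{\textsc{Guard}}

\title{Tverberg Partitions in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By Tverberg's theorem, any $n$ points in $\R^d$ can be split into
$\lceil n/(d+1)\rceil$ parts whose convex hulls have a common point.
We study the problem of finding such a partition when $d$ is fixed.
The known linear-time algorithms guarantee only about $n/d^2$ parts, and for
$d\ge3$ no exact algorithm with near-linear running time was known.

We give a Las Vegas algorithm that finds an exact Tverberg partition, together
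with a common point, in $O(n)$ expected time in every fixed dimension.
\end{abstract}

\section{Introduction}

Fix a dimension $d$, let $P$ be a set of $n$ points in $\R^d$, and put
$r=\lceil n/(d+1)\rceil$. A \emph{Tverberg partition} splits $P$ into $r$ parts
whose convex hulls share a point. Tverberg~\cite{Tv} proved that one always
exists. For generic $P$, the number $r$ cannot be increased.

Every closed halfspace that contains the common point contains a point of each
part. The partition therefore certifies that this point is a centerpoint of $P$,
and the certificate is easy to check~\cite{MS}. This has motivated a line of
fast approximation algorithms~\cite{MS,MW,RS,HZ}. To our knowledge, it has
remained open whether the full number of parts can be reached in linear or
near-linear time, even in $\R^3$.

We show that linear time suffices for every fixed $d$
(Theorem~\ref{thm:main}). The algorithm runs on the real RAM. It is randomized,
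but its output is always correct. The constant factor depends very badly on
$d$, and we do not try to optimize it.

Section~\ref{sec:known} reviews the known approaches.
Section~\ref{sec:tools} studies how the simplices around a point change as the
point moves. Section~\ref{sec:alg} gives the algorithm, first from a suitable
starting position and then in general.

\section{What Existing Tools Give}\label{sec:known}

\subsubsection*{Exact algorithms}
In the plane, Birch's proof~\cite{Bi} leads to an $O(n\log n)$ algorithm.
In higher dimensions, one can alternately exchange points between the parts and
move the common point, as in the proofs of Tverberg~\cite{Tv} and
Roudneff~\cite{Ro}. Agarwal, Sharir, and Welzl~\cite{ASW} obtain a running time
of $n^{O(d^2)}$ by a local search of this kind. A recent
preprint~\cite{Poly} gives a Las Vegas algorithm for rational inputs whose
expected time is polynomial in the bit length, with $d$ part of the input.
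That result concerns the dependence on $d$, whereas ours gives the optimal
dependence on $n$. We do not use it.

\subsubsection*{Approximation algorithms}
Miller and Sheehy~\cite{MS} find $n/(2(d+1)^2)$ parts in $n^{O(\log d)}$ time.
Mulzer and Werner~\cite{MW} find $n/(4(d+1)^3)$ parts in $d^{O(\log d)}n$ time.
Rolnick and Sober\'on~\cite{RS} and Har-Peled and Zhou~\cite{HZ} improve these
trade-offs, but for general $d$ they still lose a factor of order $d$.

\subsubsection*{Pruning on two sides}
Barba and Mulzer~\cite{BM} test in linear time whether a convex hull of points
meets an intersection of halfspaces. Building on Clarkson~\cite{Cl95}, they
replace one side by an $\varepsilon$-net and its conflict sets, and then do the
same to the other side, so that both shrink geometrically.

Our algorithm has a similar pattern, although we do not need polarity. Our two sides are the
points that must be placed into parts and the hyperplanes that confine the
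common point. In each phase, a net for the hyperplanes yields a few candidates
for the common point, and a conflict computation then retires most of the
remaining points.

The obstacle is that the constraints depend on the unknown partition, so there
is no convex program to solve. We therefore set aside a reservoir of points
that can complete any other point to a simplex. It then remains to balance
$d+1$ counters. Reservoirs come from the absorbing method for hypergraph
matchings~\cite{RRS}, and our classes and switches resemble its lattice
version~\cite{KKM}. The main work is to show that a small imbalance can be
removed \emph{exactly} by a small motion of the common point
(Lemmas~\ref{lem:gain} and~\ref{lem:exact}).

\section{Geometric Preliminaries}\label{sec:tools}

Write $D=d+1$, and identify $\R^d$ with the hyperplane $x_D=1$ of $\R^D$.
A set \emph{covers} a vector if the vector is a nonnegative combination of its
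elements. For a point of $\R^d$, this means membership in the convex hull.
A \emph{simplex} of a point set is a subset of size $D$. We write $e_i$ for
unit vectors, $\one$ for the all-ones vector, and $\|\cdot\|$ for the maximum
norm. We assume that $n$ is large, and we omit immaterial roundings.

Until Theorem~\ref{thm:main}, we assume \emph{general position}: any $D$ points
of $P$ are affinely independent, and any $D$ hyperplanes spanned by pairwise
disjoint $d$-subsets of $P$ have no common point.

We use the $\varepsilon$-net and $\varepsilon$-approximation theorems for range
spaces of bounded VC-dimension~\cite{HP}. We also use
\emph{cuttings}~\cite{Cl87}. Given $N$ hyperplanes and $t\ge2$, a solid simplex
can be partitioned in $Nt^{O(1)}$ expected time into $t^{O(1)}$ relatively open
simplices, each crossed (met but not contained) by at most $N/t$ hyperplanes.
For this, one triangulates the arrangement of a net.

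\subsection{Exchanging Points}

An \emph{exchange} replaces one point of a simplex by another point.

\begin{lemma}\label{lem:exchange}
Let $X\subseteq P$ cover $y\in\R^d$, let $|X|\ge D$, and let $p\in X$.
\begin{enumerate}
\item[(a)] Some simplex of $X$ contains $p$ and covers $y$.
\item[(b)] The simplices of $X$ that cover $y$ are connected under exchanges.
If no $d$ points of $X\setminus\{p\}$ cover $y$, then so are those among them
that contain $p$.
\item[(c)] Suppose that $X$ covers $x$, that $y$ lies on no hyperplane spanned
by $X$, and that every simplex of $X$ covering $x$ covers $y$. Then $x$ and $y$
are covered by the same simplices of $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the polytope $\{\lambda\ge0\mid\sum_{q\in X}\lambda_q q=y\}$.
A simplex covers $y$ exactly if it contains the support of a vertex.
At a vertex maximizing $\lambda_p$, the support contains $p$ or has fewer than
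$D$ points. This gives~(a).

The simplices containing a given support are connected, and the supports of two
adjacent vertices have $D+1$ points together. The graph of a polytope is
connected, and so is its part in the open halfspace $\lambda_p>0$. Under the
extra hypothesis, this part accounts for exactly the covering simplices that
contain $p$. This gives~(b).

For (c), let $T$ cover $x$ and let $q\notin T$. Exactly one other simplex of
$T\cup\{q\}$ covers $y$. By (a), some other simplex of $T\cup\{q\}$ covers $x$,
and it must be that one. Now apply~(b).
\end{proof}

Suppose that the points of $X$ are divided into $m$ \emph{classes}. The
\emph{type} of a simplex counts its points in each class. Given
$\theta\in\R^m$, a \emph{ranking} is a bijection $w$ from the classes to
$\{1,\dots,m\}$ such that $\theta_I<\theta_J$ implies $w_I<w_J$. Let $w(T)$ be
the total rank of the points of $T$. The next lemma says that moving toward
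some classes lets us use more of their points.

\begin{lemma}\label{lem:gain}
Suppose that each class $I$ has at least $D$ points and covers a vector $c_I$.
Suppose also that all simplices of $X$ covering $x=\sum_Ic_I$ have the same type
$a$. Let $T$ be one of them, and let $y=\sum_I\theta_Ic_I$ with $\theta>0$.
Then some simplex $T'$ of $X$ covers $y$ and has $w(T')\ge w(T)$ for every
ranking $w$, with strict inequality if $T$ does not cover $y$.

If $p\in T$ and all simplices of $X\setminus\{p\}$ covering $y$ have type $a$,
then we can choose $T'\ni p$.
\end{lemma}

\begin{proof}
Let $t_1<\dots<t_h$ be the values taken by $\theta$. Put
$H_l=\{I\mid\theta_I>t_l\}$, let $H_0$ consist of all classes, and put
$y_l=\sum_I\min(\theta_I,t_l)c_I$. Then $y_1=t_1x$ and $y_h=y$.
A vector $y'$ on the segment $y_ly_{l+1}$ has the form
$tx-\sum_{I\notin H_l}(t-\theta_I)c_I$ with $t\ge t_l$. If $Y\subseteq X$ covers
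$y'$, then $Y$ and the classes outside $H_l$ together cover $x$. Hence
\begin{equation}\label{eq:many}
\text{$Y$ has at least $a_I$ points of each class $I\in H_l$.}
\end{equation}

Start with $T_1=T$. The difference $y_{l+1}-y_l$ is covered by the classes in
$H_l$. So we can choose a simplex $T_{l+1}$ covering $y_{l+1}$ from $T_l$ and
these classes. Put $T'=T_h$.

Let $H=\{I\mid w_I>j\}$ for a ranking $w$ and an integer $j$. Then
$H_{l+1}\subseteq H\subseteq H_l$ for some $l$. By \eqref{eq:many}, or by the
type of $T$ if $l=0$, the simplex $T_{l+1}$ has no more points outside $H$ than
$T$ has. Later steps add points only in $H$. Summing over $j$ gives
$w(T')\ge w(T)$.

Suppose that $T$ does not cover $y$. Keep $T_l=T$ until the first $l$ for which
$T$ does not cover $y_{l+1}$. Some $y'$ on $y_ly_{l+1}$ is covered by
$T\setminus\{q\}$ for a point $q\in T$. By \eqref{eq:many}, the class of $q$ is
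outside $H_l$. Choose $T_{l+1}$ from $T\setminus\{q\}$ and the classes in $H_l$.
Then the inequality for $H=H_l$ is strict, and this set occurs for every ranking.

By Lemma~\ref{lem:exchange}(a), we can keep $p$ in every step unless $q=p$.
In that case we would end with a simplex of $X\setminus\{p\}$ that covers $y$
and has a type other than $a$, which is excluded.
\end{proof}

\subsection{Frames, Kits, and Conflict Sets}

Fix a solid $d$-simplex $Q$, the \emph{frame}, with vertices $s_i$ and
barycentric coordinates $\lambda_i$. Its $i$-th \emph{corner} is the open cone
$\{p\mid\lambda_j(p)<0\text{ for all }j\ne i\}$. Points in this corner have
\emph{color} $i$. Similar cones appear in the work of Magazinov and
P\'or~\cite{MP}. A \emph{transversal} consists of one point from each corner.

A set of colored points that misses color $i$ lies in $\{\lambda_i<0\}$, so it
covers no point of $Q$. On the other hand, the hull of every transversal
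contains $Q$ in its interior. Indeed, if a nonconstant affine function $f$
attains its maximum over $Q$ at $s_i$, then every $p$ of color $i$ has
$f(p)-f(s_i)=\sum_{j\ne i}(f(s_j)-f(s_i))\lambda_j(p)>0$.

For a transversal $\Delta$, let $\Delta[i\to p]$ be the result of replacing its
point of color $i$ by $p$. In barycentric coordinates with respect to $\Delta$,
\begin{equation}\label{eq:ratio}
\Delta[i\to p]\text{ covers }y\in Q
\iff p_i/y_i\ge p_j/y_j\text{ for all }j .
\end{equation}
In this case $p_i>0$. Note that every $p$ can replace some color.

Put $\beta=1/(128D^4)$, and fix a constant-size \emph{reference set} $W$ with
points of every color. A \emph{kit} has a fixed number, at least $D$, of points
of each color, and it approximates $W$ in the following sense. For each color
and each Boolean combination of $2D^2$ halfspaces, the fractions of the points
of that color that lie in the range differ by at most $\beta/(2D)$ between the
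kit and $W$. Let $c_i$ be a centerpoint of the points of color $i$ in $W$. Every
closed halfspace containing $c_i$ contains a point of color $i$ from every kit.
So these points cover $c_i$.

Let $x,y\in Q$. A point $p$ is \emph{shaken} at $y$, relative to $x$, if for at
least a $\beta$-fraction of the transversals $\Delta$ of $W$, some
$\Delta[i\to p]$ covers $x$ but not $y$. It \emph{keeps color} $i$ at $y$ if
$\Delta[i\to p]$ covers $y$ for at least a $1/(2D)$-fraction of them.

In either case, \emph{every kit has a transversal with the same property}.
Indeed, by \eqref{eq:ratio} the property depends on the signs of at most $D^2$
determinants, each formed by $p$, by $x$ or $y$, and by $d-1$ points of
$\Delta$. These are affine in each point of $\Delta$. Passing from $W$ to the
kit one color at a time thus changes the fraction by at most $\beta/2$.

The following lemma prunes the points.

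\begin{lemma}\label{lem:thin}
Let $x\in Q$, and let $U$ be a set of at least $16D^3$ points. In $O(|U|)$ time,
we can assign colors $\kappa(p)$ to at least half of the points of $U$ so that
the following holds. If one of them does not keep color $\kappa(p)$ at $y\in Q$,
then at least $\beta|U|$ points of $U$ are shaken at $y$.
\end{lemma}

\begin{proof}
Put $\gamma=1/(16D^3)$. For each transversal $\Delta$ of $W$ and colors
$i\ne j$, consider the points $p\in U$ for which $\Delta[i\to p]$ covers $x$.
By linear-time selection, \emph{mark} the $\lceil\gamma|U|\rceil$ of them with
the largest ratio $p_j/p_i$, or all of them if there are fewer. Each $\Delta$
marks at most $2\gamma D^2|U|$ points. The \emph{conflict set} consists of the
points marked by more than a $1/(4D)$-fraction of the transversals. It has at
most $|U|/2$ points. Assign to every other point the color that it replaces most
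often at $x$. It does so for at least a $1/D$-fraction of the transversals.

Suppose that $p$ does not keep color $i=\kappa(p)$ at $y$. Then at least a
$1/(4D)$-fraction of the transversals $\Delta$ leave $p$ unmarked and are such
that $\Delta[i\to p]$ covers $x$ but not $y$. For each of them,
$p_j/p_i>y_j/y_i$ for some $j$. The same inequality holds for the at least
$\gamma|U|$ points $q$ marked for $(\Delta,i,j)$, so $\Delta[i\to q]$ covers $x$
but not $y$. This accounts for a fraction $\gamma/(4D)=2\beta$ of all pairs
$(q,\Delta)$. The claim follows by averaging.
\end{proof}

\subsection{Gadgets}

A \emph{gadget} $g$ consists of a \emph{core} $C$ of $D$ points, a kit $K_0$,
and a kit $K_p$ for each $p\in C$, all disjoint. Its \emph{simplices} are those
of $C\cup K_0$ and of the sets $\{p\}\cup K_p$. Its \emph{walls} are the
hyperplanes spanned by its points. Our gadgets will be disjoint, so every point
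lies on walls of at most $d$ of them. The gadget is \emph{broken} at $y$,
relative to $x$, if one of its simplices covers $x$ but not $y$.

A \emph{packing} of $g$ at $y\in Q$ consists of $s\le D+1$ disjoint subsets of
$g$ that each cover $y$. If it uses $u_i$ kit points of color $i$, its
\emph{value} is
\[
u-(s-1)\one\in\mathbb Z^D .
\]
The value measures how far the use of the kits is from being evenly spread over
the colors. A \emph{state} is a packing that consists of a simplex $T$ of
$C\cup K_0$ and, for each $p\in C\setminus T$, a simplex $T_p\ni p$ of
$\{p\}\cup K_p$. States exist at every $y\in Q$, and their values have
coordinate sum $0$.

Let $\Pi$ be a partition of the colors into $m$ classes. For $v\in\R^D$, let
$\Pi v\in\R^m$ be the vector of sums over the classes. Applying $\Pi$ to a value
gives a \emph{class value}. Let $V_g(y)$ be the set of class values of the
states at $y$. There are only $O(1)$ possible such sets. We call $g$ \emph{pure}
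at $y$ if $|V_g(y)|=1$.

Let $x$ lie in the interior of $Q$. Rescale the vectors $c_i$ by positive
factors so that $x=\sum_ic_i$, and put $c_I=\sum_{i\in I}c_i$. The \emph{slice}
through $x$ is
\[
B=\Big\{y\in Q\;\Big|\;y=\sum_I\theta_Ic_I\text{ for some }\theta\in\R^m\Big\}.
\]
It is a polytope of dimension $m-1$ with $x$ in its relative interior. On $B$,
the vector $\theta=\theta(y)$ is unique and positive. A ranking for $y$ means a
ranking for $\theta(y)$.

\begin{lemma}\label{lem:gadget}
Let $y\in Q$.
\begin{enumerate}
\item[(a)] The set $V_g(y)$ is connected by steps of the form $e_I-e_J$.
\item[(b)] If $g$ is not broken at $y$ and has no wall through $y$, then
$V_g(y)=V_g(x)$.
\item[(c)] If $V_g(x)=\{v\}$ and $y\in B$, then some $v'\in V_g(y)$ has
$\langle w,v'-v\rangle\ge0$ for every ranking $w$ for $y$. If $g$ is broken at
$y$, then $0$ can be replaced by $1$.
\end{enumerate}
\end{lemma}

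\begin{proof}
By Lemma~\ref{lem:exchange}(b), each $T_p$ can be brought by exchanges into any
other admissible form, including one of the form $\Delta[i\to p]$. We can also
change $T$ by exchanges, creating or deleting a simplex $\Delta[i\to p]$ whenever
a core point $p$ leaves or enters. Each step changes the value by some
$e_i-e_j$. This proves~(a). Part~(b) follows from Lemma~\ref{lem:exchange}(c).

For (c), let $a=\Pi\one$ be the type of a transversal. Each core point replaces
some color in a transversal of $K_p$ at $x$. Put it into the class of that
color. Then the class value of any state is a constant plus the sum of
$(\text{type}-a)$ over its simplices. Since $g$ is pure, all its simplices that
cover $x$ have type $a$, so Lemma~\ref{lem:gain} applies.

Apply it to a simplex of $C\cup K_0$ that covers $x$, choosing one that does not
cover $y$ if possible. Then apply it in $\{p\}\cup K_p$, keeping $p$, for each
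core point outside the resulting simplex. If $g$ is broken only by simplices of
the sets $\{p\}\cup K_p$, take a transversal of $K_0$ as $T$, and start from such
a simplex for the corresponding $p$. That simplex contains $p$, because
transversals cover $Q$.
\end{proof}

There will not be enough kits for all cores. A core without kits is a
\emph{bare} gadget. Its state is the core itself, with value $0$. We call it
broken at $y$ if the core covers $x$ but not $y$, or if a core point is shaken.
This depends only on the position of $y$ with respect to $O(1)$ hyperplanes,
which we take as its walls. A broken bare gadget stays broken whichever kits it
receives later.

\section{A Linear-Time Algorithm}\label{sec:alg}

We first assume that we are given a starting position, as defined below.
Section~\ref{sec:final} shows how to find one.

The set $P$ is split into $G$ cores and a \emph{reservoir} of colored points that
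contains all kits. Let $R_i$ be the number of reservoir points of color $i$.
Each gadget has a current packing. The \emph{excess} is
\[
E=\sum_g(\text{current value of }g)+(r-G)\one-R .
\]
As long as all packings are states, its coordinates sum to $Dr-n\in[0,d]$.
Our goal is to reach $E\le0$ with all packings at a common point $z\in Q$. If
the packings then have $s$ parts in total, at least $r-s$ reservoir points of
each color are unused. Transversals of these supply the missing parts. Surplus
points or parts can be added to any part.

We maintain a family of \emph{danger cells} in $Q$ that only grows. Points of $Q$
outside them are \emph{safe}. Some core points $p$ are \emph{protected}: they
have an assigned color $\kappa(p)$ that they keep at every safe point. If a whole
core is protected, then at every safe point, and with any kits, the gadget has a
state of value $\one-\sum_{p\in C}e_{\kappa(p)}$. This is its \emph{default}.

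We use constants $\alpha,\Lambda,\Gamma$, chosen in this order and depending only
on $d$, with $\alpha$ small and $\Lambda,\Gamma$ large. A \emph{position}
consists of a safe point $x$, a partition $\Pi$, a number $k$, and a set $\cA$ of
\emph{active} gadgets, subject to three conditions.
\begin{enumerate}
\item[(1)] Every active gadget has kits and is in a state at $x$. At most $k$ of
them are impure at $x$. Moreover, $\|\Pi E\|\le k$.
\item[(2)] The danger cells cover $\partial Q$. Each has a \emph{list} of
$\Lambda k$ active gadgets that are broken at all its points, relative to $x$.
\item[(3)] At most $2D\Lambda k/\beta$ core points are unprotected. Every
inactive gadget has a protected core and is in a state, possibly at another
point, with the class value of its default.
\end{enumerate}
Let $\ell(y)$ be the number of active gadgets broken at $y$. By (2), every
$y\in Q$ with $\ell(y)<\Lambda k$ is safe.

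An \emph{$(I,J)$-switch} is a gadget with a second state, at the same point as
its current one, whose class value is larger by $e_I-e_J$. The same definition
applies to single colors. A \emph{starting position} has $k=\Omega(n)$, has
$O(1)$ danger cells, and satisfies one more condition for some $k_0\ge k$.
\begin{enumerate}
\item[(4)] We have $\|E\|\le k$. The colors of each class are connected by pairs
that have $\Gamma k_0$ switches in each direction. At each safe point, the
current states and the second states of these switches remain valid for all but
$2k_0$ gadgets. The reservoir has unassigned kits for $2k_0$ gadgets.
\end{enumerate}

\subsection{Description of the Algorithm}

We need a subroutine $\Guard(\cS,h,x)$, where $\cS$ is a set of gadgets that
contains all unprotected core points. It computes a cutting of $Q$ in which each
cell is crossed by at most $h$ walls of $\cS$. A cell becomes a danger cell if at
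least $h$ gadgets of $\cS$ whose walls do not cross it are broken on it, relative
to $x$. These gadgets form its list. Then, as long as the set $U$ of unprotected
points has more than $2Dh/\beta$ elements, it applies Lemma~\ref{lem:thin} and
declares the colored points protected.

\medskip\noindent
\textbf{While $k>\log^4n$,} perform a \emph{phase}, consisting of Steps 1--4.

\smallskip\noindent\textbf{Step 1.}
Compute a cutting of $Q$ in which each cell is crossed by at most
$k/\Gamma^{D^2+2}$ active walls. Take one candidate $x'$ from each cell. For a
candidate, let $n_V$ be the number of active gadgets with $V_g(x')=V$. We wish to
distribute these gadgets over the class values in $V$, giving at least
$\alpha n_V/|V|$ to each, so that $\|\Pi E\|\le k/(2\Gamma^{D^2+1})$. With
fractions allowed, this is a linear program of constant size. Find a candidate
with $\ell(x')\le\Lambda k/2$ for which it is feasible. Round the solution,
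changing each number by at most $1$.

\smallskip\noindent\textbf{Step 2.}
Let $\cS$ consist of the active gadgets that are broken at $x'$, are impure at
$x$ or at $x'$, or have an unprotected core point. Put them into states at $x'$
with the chosen class values. All other gadgets keep their states.

\smallskip\noindent\textbf{Step 3.}
Call an active gadget \emph{flexible} for $\{I,J\}$ if two elements of $V_g(x')$
differ by $e_I-e_J$. Choose $l\in\{1,\dots,D^2\}$ so that for no pair the number
of flexible gadgets lies in $[k/\Gamma^{l+1},k/\Gamma^l)$. Obtain $\Pi'$ by
merging all pairs with at least $k/\Gamma^l$ flexible gadgets, and record their
switches. Put $k'=D^2k/\Gamma^{l+1}$.

\smallskip\noindent\textbf{Step 4.}
Delete from the lists all gadgets broken at $x'$. Call
$\Guard(\cS,\Lambda k',x')$, and shorten all lists to length $\Lambda k'$. An
active gadget stays active if it is on a list, is impure at $x'$ for $\Pi'$, or
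has an unprotected core point. Continue with $x',\Pi',k'$.

\medskip\noindent
\textbf{After the last phase,} finish as follows.

\smallskip\noindent\textbf{Step 5.}
Find a vertex $z\in Q$ of the arrangement of active walls with
$\ell(z)<\Lambda k$, and packings at $z$ for the active gadgets, such that
$\Pi E\le0$ and at most $\Lambda k$ gadgets change their packing.

\smallskip\noindent\textbf{Step 6.}
Put each inactive gadget whose state is not valid at $z$ into its default. If it
is bare, first give it kits.

\smallskip\noindent\textbf{Step 7.}
Undo the merges in reverse order, and finally split the classes of the starting
position into single colors. After each split, flip recorded switches that are
valid at $z$ until no class has positive excess.

\subsection{Running Time}

Number the positions $s=1,2,\dots$, and let phase $s$ lead from position $s$ to
position $s+1$. We write $x_s,\Pi_s,k_s,\cS_s$ accordingly. Each phase divides
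$k$ by a factor between $2$ and $\Gamma^{D^2+1}$.

By Lemma~\ref{lem:gadget}(b) and conditions (1) and (3),
\begin{equation}\label{eq:S}
|\cS_s|\le\Lambda k_s/2+k_s+d+2D\Lambda k_s/\beta .
\end{equation}
So each phase adds $O(1)$ danger cells, and position $s$ has $O(sk_s)$ active
gadgets. Step~1 examines $s^{O(1)}$ candidates, and the phase takes
$s^{O(1)}k_s$ expected time. Since $k_s=O(n/2^s)$, all phases together take
$O(n)$ expected time.

In Step~5 we have $k=\Theta(\log^4n)$ and $|\cA|=O(k\log n)$. We try all
vertices. For each, we use dynamic programming over the partial sums of the class
values and the number of changed gadgets. This takes $\log^{O(1)}n$ time.
Steps 6 and~7 take $O(n)$ time.

\subsection{Correctness}

We show that the searches in Steps 1 and~5 succeed, that each phase produces a
position, and that Step~7 has enough switches.

\paragraph{Moving in the Slice.}
Fix a position, and let $B$ be the slice through $x$. In this paragraph and in
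Lemma~\ref{lem:exact}, the constants in error terms $O(k)$ do not depend on
$\Lambda$ or $\Gamma$.

For $y\in B$ and $g\in\cA$, define a distribution $\pi_g^y$ on $V_g(y)$. With
probability $\alpha$, choose a uniform element. Otherwise, choose the element
from Lemma~\ref{lem:gadget}(c), or any element if $g$ is impure at $x$. Let $F^y$
be the expectation of the resulting vector $\Pi E$.

Let $w$ be a ranking for $y$. For small $\alpha$, each broken gadget that is pure
at $x$ raises $\langle w,\Pi E\rangle$ by at least $1/2$ in expectation. By
Lemma~\ref{lem:gadget}(b), all but $d$ of the unbroken pure gadgets contribute
nothing. Hence $\langle w,F^y\rangle\ge\ell(y)/2-O(k)$.

We make this choice continuous. Around each point of $B$, take a ball that meets
only the active walls through that point, and on which its strict inequalities
among the $\theta_I$ persist. Choose finitely many of these balls, with centers
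$y_i$, that cover $B$. Let $(\xi_i)$ be a subordinate partition of unity, and put
$F(y)=\sum_i\xi_i(y)F^{y_i}$. If $\xi_i(y)>0$, then every ranking for $y$ is one
for $y_i$. Also, $y$ and $y_i$ are covered by the same simplices in all but $d$
active gadgets. Thus, for every ranking $w$ for $y$,
\begin{equation}\label{eq:F}
\langle w,F(y)\rangle\ge\ell(y)/2-O(k),
\qquad\qquad 0\le\sum_IF_I(y)\le d .
\end{equation}

\begin{lemma}\label{lem:degree}
Let $m\ge2$. Then $F$ maps $\partial B$ into $\R^m\setminus\R\one$, and this map
is not homotopic to a constant.
\end{lemma}

\begin{proof}
Let $y\in\partial B$. Then $y\in\partial Q$, so $\ell(y)\ge\Lambda k$. Subtract
the mean from a ranking for $y$ to obtain $\bar w$. By \eqref{eq:F},
$\langle\bar w,F(y)\rangle>0$ for large $\Lambda$. Since $\theta(y)$ is not
constant and is ordered like $\bar w$, also
$\langle\bar w,\theta(y)\rangle>0$. So the segment from $F(y)$ to $\theta(y)$
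avoids $\R\one$. Finally, $\theta$ induces an affine isomorphism from the affine
hull of $B$ to $\R^m/\R\one$ that sends $x$ to $0$.
\end{proof}

\begin{lemma}\label{lem:phase}
Step~1 succeeds, and the phase ends in a position. Afterwards, $\|\Pi E\|\le k'$
holds even for the old partition $\Pi$, and each merged pair has
$\Omega(\Gamma k')$ switches in each direction. At every safe point, at most
$2\Lambda k'$ gadgets of $\cS$ are broken relative to $x'$.
\end{lemma}

\begin{proof}
Some $y\in B$ has $F(y)\in\R\one$. This is trivial for $m=1$ and follows from
Lemma~\ref{lem:degree} otherwise. By \eqref{eq:F}, $\|F(y)\|\le d$ and
$\ell(y)=O(k)$. Let $x'$ be the candidate in the cell of $y$. Then
$\ell(x')\le\Lambda k/2$. For each $i$ with $\xi_i(y)>0$, all but
$k/\Gamma^{D^2+2}+d$ gadgets have $V_g(y_i)=V_g(x')$. For the exceptions, replace
$\pi_g^{y_i}$ by the uniform distribution on $V_g(x')$. For large $\Gamma$,
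averaging with the weights $\xi_i(y)$ gives a feasible solution of the linear
program.

An active gadget outside $\cS$ is unbroken and pure at $x'$. So its state is
valid there and has the chosen class value. After rounding,
$\|\Pi E\|\le k/\Gamma^{D^2+1}\le k'/D^2$. By Lemma~\ref{lem:gadget}(a), a gadget
that is impure for $\Pi'$ is flexible for a pair that was not merged. There are
at most $k'$ such gadgets. This gives~(1). Each element of $V$ is used at least
$\alpha n_V/|V|-1$ times, which gives the number of switches.

Every old list retains $\Lambda k/2\ge\Lambda k'$ gadgets. Their simplices that
cover $x$ also cover $x'$. This gives~(2). The point $x'$ lies in no old danger
cell because $\ell(x')<\Lambda k$. It lies in no new one because nothing is
broken at $x'$ relative to $x'$.

After any call $\Guard(\cS,h,x')$, at most $2h$ gadgets of $\cS$ are broken at a
safe point. If a newly protected point does not keep its color at some point,
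then more than $2Dh$ core points are shaken there, by Lemma~\ref{lem:thin}. So
more than $2h$ gadgets are broken, and that point is not safe. Finally, a gadget
that becomes inactive is pure at $x'$ and has its default available there. This
gives~(3).
\end{proof}

\paragraph{Reaching the Exact Count.}
States use up to $d$ points too many. To save these points, the common point must
lie on faces of lower dimension.

\begin{lemma}\label{lem:exact}
Step~5 succeeds.
\end{lemma}

\begin{proof}
\emph{A cell complex.}
Consider the pairs $(g,T)$, where $T$ is a simplex of $g\in\cA$. Two points
$y,y'$ define the range of those pairs for which $y$ is interior to the hull of
$T$ and $T$ does not cover $y'$. This range space has bounded VC-dimension. With
probability at least $1/2$, a random sample of $O(\log n\log\log n)$ pairs meets
every range with at least $k$ pairs. Since $|\cA|\ge k$, with probability
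$1-o(1)$ it involves no gadget twice. Fix a sample with both properties, and call
its gadgets \emph{special}.

For $y\in Q$ we define a \emph{base packing} of each active gadget. If $(g,T)$ is
in the sample, choose a kit $K$ of $g$ with $T\subseteq C\cup K$. Fix a
triangulation of the hull of $C\cup K$, with vertices in this set, that has $T$
as a cell. The \emph{main part} is the vertex set of the smallest face containing
$y$. If $g$ is not special, the main part is a fixed transversal of $K_0$.

Each core point $p$ gets a fixed transversal $\Delta_p$ from a kit of its own,
different from the kit of the main part. We use $K_p$ if $g$ is not special. If
$p$ is not in the main part, write $y$ as a convex combination of
$\Delta_p\cup\{p\}$ with the largest possible weight on $p$. Its support is a
further part. It contains $p$, misses a point of $\Delta_p$, and is a face of a
fixed triangulation of the hull of $\Delta_p\cup\{p\}$.

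The points with the same base packings and the same smallest face of $Q$ form a
relatively open polytope, which we call a \emph{cell}. Let $E(\sigma)\in\mathbb
Z^m$ be the vector $\Pi E$ given by the base packings on the cell $\sigma$. When
we pass to the boundary of a cell, parts can only shrink, and a new part appears
for each core point that leaves a main part. Neither change increases a
coordinate of the value. Hence the cells form a regular cell complex on $Q$, with
the following properties.
\begin{enumerate}
\item[(i)] If $\sigma'$ lies in the closure of $\sigma$, then
$E(\sigma')\le E(\sigma)$.
\item[(ii)] If $\sigma$ lies in the interior of $Q$, then
$\sum_IE_I(\sigma)\le\dim\sigma$. Indeed, all core points are used, so the sum
equals $Dr-n-\sum_Y(D-|Y|)$, where $Y$ ranges over the parts. The codimension of
$\sigma$ is at most $\sum_Y(D-|Y|)$.
\item[(iii)] Two points of one closed cell are covered by the same simplices in
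all but $2k+2d$ active gadgets, because neither of their two ranges meets the
sample.
\end{enumerate}

\emph{Walks with unit steps.}
A gadget that is not special and has no wall through $y$ has a \emph{profile}
$(\tau,V)$ at $y$. Here $V=V_g(y)$, and $\tau\in V$ is the class value of its
base packing, which is a state. For each triple $\phi=(\tau,V,v)$ with $v\in V$,
fix a path from $\tau$ to $v$ as in Lemma~\ref{lem:gadget}(a). Moving gadgets of
this profile along the path, one after another, changes $\Pi E$ in steps
$e_I-e_J$.

We record this walk on $[0,\infty)$. Subdivide each unit interval into as many
edges as the path has steps, or leave it whole if $v=\tau$. For a vertex $\mu$,
let $\gamma_\phi(\mu)$ be the accumulated change. It equals $\mu(v-\tau)+O(1)$
and requires $\lceil\mu\rceil$ gadgets. For $y\in B$, put
\[
\mu_\phi(y)=\max\Big\{0,\;\sum_i\xi_i(y)\sum_g\pi_g^{y_i}(v)-ck\Big\},
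\]
where $g$ ranges over the gadgets with profile $(\tau,V)$ at $y_i$. By (iii), we
can choose the constant $c$ so that at every point of the closed cell of $y$, at
least $\sum_{v\in V}\lceil\mu_{(\tau,V,v)}(y)\rceil$ gadgets have profile
$(\tau,V)$.

Form the product of our complex with all the subdivided half-lines. Give a vertex
$(z,\mu)$ of the product the \emph{label} $E(z)+\sum_\phi\gamma_\phi(\mu_\phi)$.
Let $Z(y)$ be the smallest closed product cell containing $(y,\mu(y))$. For each
vertex $(z,\mu)$ of $Z(y)$, the label is attained as $\Pi E$ by actual packings
at $z$. By (iii), it equals $F(y)+O(k)$.

\emph{A balanced cell.}
For a product cell $Z$, let $\Omega_Z$ be the set of classes in which the label of
some vertex of $Z$ is positive. We claim that some $Z(y)$ contains a cell $Z$ of
dimension at most $m-1$ for which $\Omega_Z$ is empty or contains all classes.
This is trivial for $m=1$.

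Let $m\ge2$, and suppose that there is no such cell. Consider the subcomplex
$\bigcup_yZ(y)$. By induction on the dimension, we can map its $(m-1)$-skeleton
continuously so that each cell $Z$ goes into the convex hull of
$\{e_I\mid I\in\Omega_Z\}$. The image avoids $\R\one$. Since $\dim B=m-1$,
cellular approximation deforms $y\mapsto(y,\mu(y))$ into this skeleton, keeping
the image of $y$ inside $Z(y)$. Let $\psi\colon B\to\R^m\setminus\R\one$ be the
composition.

If $\psi_J(y)>0$, then $F_J(y)\ge-O(k)$. For $y\in\partial B$, \eqref{eq:F} gives
a class $I$ with $F_I(y)\le-\Omega(\Lambda k)$. For large $\Lambda$, this forces
$\psi_I(y)=0$. So $F(y)$ and $\psi(y)$ are both smaller in coordinate $I$ than in
coordinate $J$, and the segment between them avoids $\R\one$. Thus $F$ is
homotopic to $\psi$ on $\partial B$. As $\psi$ extends to $B$, this contradicts
Lemma~\ref{lem:degree}, and the claim follows.

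\emph{Conclusion.}
For $y$ and $Z$ as in the claim, the coordinates of $F(y)$ are all at most $O(k)$
or all at least $-O(k)$. By \eqref{eq:F}, $\|F(y)\|=O(k)$ and $\ell(y)=O(k)$. By
(iii), $\ell=O(k)$ on the closed cell of $y$. So this cell is safe and lies in the
interior of $Q$.

Write $Z$ as the product of a cell $\sigma$ and a cube of dimension $j$. Take the
coordinatewise maximum of the labels of its vertices. Each direction of the cube
adds at most $1$ to its coordinate sum. By (i) and (ii), this sum is at most
$\dim\sigma+j\le m-1$. The labels are integral, so $\Omega_Z$ cannot contain all
$m$ classes. Hence it is empty, and any vertex $(z,\mu)$ of $Z$ gives packings at
$z$ with $\Pi E\le0$.

The point $z$ is the intersection of the affine hulls of its parts, so it is a
vertex of the arrangement of walls. Finally, consider a gadget that is not
special, is pure at $x$, is unbroken at $z$, and has no wall through $z$. By
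Lemma~\ref{lem:gadget}(b), it can return to its old state without changing
$\Pi E$. So only $O(k)$ gadgets need to change, which is at most $\Lambda k$.
\end{proof}

\paragraph{Undoing the Merges.}
In the next proof, hidden constants may depend on $\Lambda$, but not on $\Gamma$.

\begin{lemma}\label{lem:undo}
Steps 6 and 7 succeed and end with $E\le0$.
\end{lemma}

\begin{proof}
The point $z$ is safe. So defaults are available, and by (4) there are enough
kits. By (3), Step~6 preserves $\Pi E\le0$ for the final partition.

Fix a phase $s$. We claim that $\|\Pi_sE\|=O(k_{s+1})$ after Step~6. This bound
held right after the phase. By \eqref{eq:S}, only $O(k_{s+1})$ gadgets belong to a
later set $\cS_{s'}$ or change in Step~5. Consider any other gadget $g$ that
changes in Step~6.
\begin{itemize}
\item If $g\in\cS_s$, then $g$ is broken at $z$ relative to $x_{s+1}$. By
Lemma~\ref{lem:phase}, there are $O(k_{s+1})$ such gadgets.
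\item If $g\notin\cS_s$, then in position $s$ it was inactive, or it was pure with
a protected core. In both cases, its state has the same $\Pi_s$-value as its
default.
\end{itemize}
This proves the claim. The switches of phase $s$ belong to $\cS_s$. So, for the
same reasons, all but $O(k_{s+1})$ of them are unchanged and have both states
valid at $z$.

Suppose that phase $s$ merged classes, and that Step~7 has reached
$\Pi_{s+1}E\le0$. Inside each class of $\Pi_{s+1}$, route the positive entries of
$\Pi_sE$ to the negative ones along a spanning tree of merged pairs. This takes
$O(k_{s+1})$ flips and yields $\Pi_sE\le0$. At most $d$ phases merge classes, so
earlier flips affect only the constants. Each merged pair has
$\Omega(\Gamma k_{s+1})$ switches in each direction, which suffices for large
$\Gamma$.

It remains to split the starting classes. By (4), only $O(k_0)$ gadgets have
changed since the start. So $\|E\|=O(k_0)$, and all but $O(k_0)$ of the initial
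switches can be used. The same routing gives $E\le0$.
\end{proof}

\subsection{The Final Algorithm}\label{sec:final}

We find a starting position from a model of $P$ of constant size. Let
$\varepsilon>0$ be a small constant. By Matou\v sek's partition
theorem~\cite{Ma}, we can find in $O(n)$ time a set $P'$ of at least
$(1-\varepsilon)n$ points, split into $N=O_\varepsilon(1)$ \emph{groups} of equal
size $n'$, such that every hyperplane meets the hulls of at most $\varepsilon N$
groups. Let $A$ contain one \emph{representative} of each group.

Given a point $x$ and a $D$-tuple of points, consider the $D$ determinants
obtained by replacing one entry by $x$. A tuple from $P'$ is \emph{faithful} if
these are nonzero and have the same signs as for its representatives. Then either
both tuples have $x$ in the interior of their hulls, or neither covers $x$. For
every $x$, all but an $O(\varepsilon)$-fraction of the tuples are faithful. To see
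this, pass to the representatives one entry at a time. A determinant can vanish or
change sign only if the hull of some entry's group meets a hyperplane chosen in
terms of $x$ and the other entries.

Call a tuple in $A^D$ \emph{interior} if $x$ lies in the interior of its hull.
The \emph{load} of $p\in A$ under a symmetric function $\omega$ on $A^D$ is
$\Ex_t\,\omega(p,t)$, with $t$ uniform in $A^d$. We need an almost perfect
fractional partition that uses every interior tuple.

\begin{lemma}\label{lem:frac}
Let $1/2=\delta_0>\dots>\delta_L>0$. There are numbers $S_l$, depending only on
$d$ and $\delta_0,\dots,\delta_l$, with the following property. For small
$\varepsilon$, there are a point $x$ and symmetric functions
$\omega_l\colon A^D\to[0,S_l]$, for $0\le l\le L$, that vanish on tuples not
covering $x$ and are at least $1/2$ on interior tuples. Under $\omega_l$, all
loads are at most $1$, and their average is at least $1-\delta_l$.
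\end{lemma}

\begin{proof}
Call $x$ \emph{deep} for weights $u\colon A\to[0,1]$ if every closed halfspace
containing $x$ has at least a $1/(2D)$-fraction of the weight. Let $\bar u$ be the
average weight, and let $u(T)$ be the product of the weights in a tuple $T$. If
$x$ is deep, a weighted sample of constant size covers $x$ with probability at
least $1/2$, by the $\varepsilon$-net theorem. Carath\'eodory's theorem and a
union bound give $\Ex_T[u(T)\cdot1_{T\text{ covers }x}]\ge2c_0\bar u^D$ for some
$c_0=c_0(d)>0$. Put $b_l=(2/\delta_l)^D/c_0$.

We seek $x$ in the hull of $A$, a symmetric $\chi\colon A^D\to[0,1]$, and weights
$u_l$ with three properties. First, $\chi$ is $1$ on interior tuples and $0$ on
tuples not covering $x$. Second, $x$ is a weighted centerpoint for $u_L$. Third,
\[
u_{-1}(p)=1-\tfrac12\Ex_t\chi(p,t),\qquad
u_l(p)=\frac{u_{l-1}(p)}{1+b_l\,\Ex_t[\chi(p,t)u_l(t)]}\quad(0\le l\le L).
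\]
These requirements define a correspondence on a compact convex set, with closed
graph and nonempty convex values. Kakutani's theorem gives a solution.

Put $\omega_l(T)=\chi(T)\big(\frac12+\sum_{j=0}^lb_ju_j(T)\big)$. The load of $p$
is then $1-u_l(p)$. If $x$ is deep for $u_l$, then
$1\ge b_l(2c_0\bar u_l^D-O(\varepsilon))$, so $\bar u_l\le\delta_l/2$. This
applies to $l=L$. Suppose that $\bar u_l>\delta_l$ for some $l$. The difference
$u_l-u_L$ is the load of a symmetric function supported on tuples that cover $x$.
So every closed halfspace containing $x$ has at least a $1/D$-fraction of it.
Since $\bar u_L\le\bar u_l/2$, the point $x$ is deep for $u_l$. This is a
contradiction.
\end{proof}

\begin{lemma}\label{lem:frame}
There is a constant $c_1=c_1(d)>0$ such that, for small $\varepsilon$ and this
$x$, some frame $Q$ with facet hyperplanes spanned by $A$ has the following
properties. Each corner contains at least $c_1n$ points of $P'$. For each $i$, at
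least a $c_1$-fraction of the $D$-tuples from $P'$ cover $x$ and lie in
$\{\lambda_i>0\}$.
\end{lemma}

\begin{proof}
The function $\omega_0$ shows that a constant fraction of $A^D$ is interior. If a
semi-algebraic relation of bounded complexity holds on a constant fraction of a
product of finite sets, then it holds on a full product of subsets of constant
relative size~\cite{FGLNP}. So there are sets $A_1,\dots,A_D\subseteq A$ of size
$\Omega(N)$ whose product consists of interior tuples.

These tuples all have the same orientation, because each entry lies on the same
side of the opposite facet as $x$. By multilinearity, any points chosen one from
each hull are affinely independent. That is, the sets are well separated. For $d$
well separated sets in general position, there is a hyperplane through one point
of each that has any prescribed numbers of their other points on its positive
side, where the side is determined by the orientation~\cite{BHJ,SZ}.

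Apply this to $(A_j)_{j\ne i}$. We get an affine function $f_i$ that is positive
at $x$, on $A_i$, and on exactly $\lfloor|A_j|/(4D)\rfloor$ points of each $A_j$
with $j\ne i$. At least half of the points $p\in A_j$ have $f_i(p)<0$ for all
$i\ne j$. Pick such a point $p_j$ for each $j$.

The matrix $(f_i(p_j))$ is negative off the diagonal. It maps the positive vector
of barycentric coordinates of $x$ to a positive vector. So it is a nonsingular
M-matrix, and its inverse is nonnegative. Hence the $f_i$ are linearly
independent, and a combination of them with positive coefficients equals $1$.
After scaling, they are the barycentric coordinates of a simplex $Q$. Both
properties hold for $A$ by construction. They carry over to $P'$ with error
$O(\varepsilon)$.
\end{proof}

\begin{lemma}\label{lem:start}
In $O(n)$ expected time, we can compute data that form a starting position with
probability at least some positive constant depending only on $d$.
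\end{lemma}

\begin{proof}
\emph{Constants.}
Let $\rho>0$ be small in terms of $d$. We write $a\ll b$ if $a$ is sufficiently
small in terms of $b$ and $d$. Put $\zeta_1=1/2$. For $l=1,\dots,D^2$, choose in
turn
\[
\vartheta_l\ll\zeta_l,\qquad\eta_l\ll\vartheta_l,\qquad
\delta_l\ll\eta_l,\qquad\zeta_{l+1}\ll\eta_l/S_l .
\]
Choose $\varepsilon$ last. Take $x$ and $Q$ from Lemmas~\ref{lem:frac}
and~\ref{lem:frame}. In each corner, compute a $\beta/(4D)$-approximation of the
points of $P'$, for the ranges that define kits. Together these form $W$.

A \emph{random gadget} has a core drawn uniformly from $P'$ and kit points drawn
uniformly from the points of $P'$ in the corners, conditioned on forming a
gadget. If the kit size is a large constant depending only on $d$, the condition
has probability at least $1/2$. It can be tested in constant time.

For each pair of colors, consider the probability that a random gadget has two
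states at $x$ whose values differ by $e_i-e_j$. For some $l$, none of these
probabilities lies in $[\zeta_{l+1},\zeta_l)$. Let $\Pi$ merge the pairs whose
probability is at least $\zeta_l$. By Lemma~\ref{lem:gadget}(a) for single colors,
a random gadget is impure for $\Pi$ with probability at most $D^2\zeta_{l+1}$. Put
$k_0=\vartheta_ln$ and $k=\eta_ln$.

For $x$, only its face in the arrangement of hyperplanes spanned by $A$ matters,
so we fix one point in each face. There are then $O(1)$ choices for $x,Q,l,\Pi$.
The algorithm guesses them at random, and it finds $\omega_l$ by a linear program
of constant size. Assume that the guess is right.

\emph{The reservoir.}
Draw $2\rho n$ independent random gadgets, each with $D^2+D$ further random points
of every color. Discard each one that repeats a point, or shares a point with
another one or with $W$. For small $\rho$, a gadget without repeats that avoids
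$W$ survives with probability at least $1/2$, whatever its points are.

The survivors of the first half become gadgets. Each chooses a value $v$ uniformly
among the values of its states at $x$, and takes such a state. Its kits and
$v_i+D$ of its further points of color $i$ go into the reservoir. From the
survivors of the second half we take only the kits, as a \emph{pool}. We also add
$W$ to the reservoir, and at most $d$ more colored points to make its size
congruent to $n$ modulo $D$.

The chosen gadgets and the reservoir, up to $O(1)$ points, split into simplices
that cover $x$, each lying within a single draw. These are the simplices of the
states together with transversals. The further points were chosen to make this
possible. Call these simplices \emph{reserved}, and order each arbitrarily.

By the bounded differences inequality, the following hold with probability
$1-o(1)$.
\begin{itemize}
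\item The pool can equip $\Omega(\rho n)$ gadgets.
\item Each merged pair has $\Omega(\zeta_l\rho n)\ge\Gamma k_0$ switches in each
direction.
\item For each $i$, there are $\Omega(\rho n)$ gadgets whose core covers $x$ and
lies in $\{\lambda_i>0\}$.
\item Each $D$-tuple of groups contains $O(\rho n/N^D)$ reserved simplices. For
small $\rho$, this is at most $\lfloor n'/(2DN^d)\rfloor$, and at least half of
each group is still free.
\end{itemize}
The expected number of unfaithful reserved simplices is $O(\varepsilon n)$.

\emph{The other cores.}
Give each interior tuple $t\in A^D$ the quota
$\lfloor n'\omega_l(t)/(DN^d)\rfloor$. By the load bound, the quotas ask for at
most $n'$ points of each group. Subtract from each quota the number of reserved
simplices in its groups. The remaining reserved simplices are unfaithful. So a
further total reduction of $O(\varepsilon n)$, in expectation, makes the quotas
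fit the free points. Fill them using an independent random order of the free
points of each group. A given $D$-tuple of points is formed with probability
$O(S_l/n^d)$.

The resulting simplices that cover $x$ become bare gadgets. In expectation,
$O((\delta_l+S_l\varepsilon)n)$ points are left. Group them into cores
arbitrarily, and give them kits from the pool and any states at $x$. Only these
cores and $O(1)$ reservoir points make the coordinates of $E$ unequal. By Markov's
inequality, with probability at least $0.9$ there are at most $k/2$ such cores and
$\|E\|\le k$.

\emph{Danger cells.}
Make each facet $\{\lambda_i=0\}$ of $Q$ a danger cell. Its list consists of
gadgets whose core covers $x$ and lies in $\{\lambda_i>0\}$. Call $\Guard$ on all
gadgets with $h=k_0$. This leaves $O(k_0)$ unprotected points. Call $\Guard$ on
their gadgets with $h=\Lambda k$. Shorten all lists to length $\Lambda k$. The
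first call creates $(1/\vartheta_l)^{O(1)}$ cells, so altogether $O(k_0)$ gadgets
are listed.

Let $\cA$ consist of the listed gadgets, those with an unprotected point, and those
whose class value differs from that of their default. Give each bare active gadget
the kits of a random unused member of the pool.

\emph{Purity.}
For a bare gadget $g$, let $q_g$ be the fraction of the pool whose kits would make
it impure at $x$. By the bound $O(S_l/n^d)$ above, the expectation of $\sum_gq_g$
is $O(S_l\zeta_{l+1}n)$. A bare gadget whose class value differs from that of its
default has $q_g=1$. Among the drawn gadgets, $O(\zeta_{l+1}n)$ are impure in
expectation. So with probability at least $0.9$, only $O(k_0)$ gadgets ask for
kits, and at most $k/2$ drawn or formerly bare active gadgets are impure. Since
$\vartheta_l$ is small, the pool suffices and retains kits for $2k_0$ gadgets.

This gives (1). Conditions (2)--(4) follow from the construction and from the
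properties of $\Guard$ shown in the proof of Lemma~\ref{lem:phase}.
\end{proof}

\begin{theorem}\label{thm:main}
Let $d$ be fixed. Given $n$ points in $\R^d$, a Las Vegas algorithm computes in
$O(n)$ expected time a partition into $\lceil n/(d+1)\rceil$ parts and a point that
lies in the convex hull of every part.
\end{theorem}

\begin{proof}
If $n$ is below a suitable constant, use brute force. Otherwise, run the procedure
of Lemma~\ref{lem:start} and then Steps 1--7. Abort if a step fails or if the time
exceeds a large constant times $n$. Before surplus points are added, each part has
constant size, so the output can be checked in $O(n)$ time. By Lemmas
\ref{lem:phase}, \ref{lem:exact}, \ref{lem:undo}, and~\ref{lem:start}, a trial
succeeds with constant probability. Repeat until one does.

To remove the assumption of general position, perturb the coordinates by
independent infinitesimals~\cite{Yap}. Use bottom-vertex triangulations for the
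cuttings and centroids for the candidates. Then every point that the algorithm
constructs is a rational function of bounded degree in $O(1)$ input points, so each
test takes constant time. The partition is valid for arbitrarily small
perturbations of $P$. By compactness it is valid for $P$, with the limit of $z$ as
a common point.
\end{proof}

\end{document}
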